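\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
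\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[$\LL$-invariants and mod $p$ multiplicities]{On $\LL$-invariants, mod $p$ multiplicities and the simplicity of exceptional zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight $k$ on $\Gamma_0(Np)$, where the prime $p$ does not divide $N$. It is conjectured that the $\LL$-invariant of $f$ is non-zero. We prove that for each $k\geq4$, any given number is the $\LL$-invariant of at most $2\,[\SL_2(\ZZ):\Gamma_0(Np)]$ such newforms. This bound is independent of the weight and requires no hypothesis on $p$, on $N$ or on the residual representations. It follows that the non-vanishing conjecture holds for $100\%$ of newforms as the weight grows. We also prove a similar bound for Teitelbaum's $\LL$-invariants on Mumford curves, which applies to Hilbert modular forms at primes of local degree one.
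\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $p$ be a prime, let $N$ be a positive integer prime to $p$ and let $f$ be a newform of even weight $k$ on $\Gamma_0(Np)$. Its $U_p$-eigenvalue is $\varepsilon_f\,p^{k/2-1}$ for a sign $\varepsilon_f$. When $\varepsilon_f=1$, the interpolation property forces the $p$-adic $L$-function $L_p(f,s)$ to vanish at the central point, and Mazur, Tate and Teitelbaum \cite{mtt} predict that
\begin{equation}\label{eqn:mtt}
\ord_{s=k/2}L_p(f,s)=1+\ord_{s=k/2}L(f,s).
\end{equation}
The first derivative at this exceptional zero is known. Writing $\LL_f$ for the Fontaine--Mazur $\LL$-invariant of $f$ \cite{mazur} and $L^{\mathrm{alg}}(f,k/2)$ for the algebraic part of the central value, one has
\begin{equation}\label{eqn:ezf}
L_p'(f,k/2)=\LL_f\cdot L^{\mathrm{alg}}(f,k/2).
\end{equation}
This is due to Greenberg and Stevens \cite{gs} in weight two, and to Kato--Kurihara--Tsuji and Stevens in general. See \cite{colmezzeros} for an account, and for the agreement of the various definitions of $\LL_f$. Thus, when $L(f,k/2)\neq0$, the prediction \eqref{eqn:mtt} is equivalent to the assertion
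\begin{equation}\label{eqn:conj}
\LL_f\neq0.
\end{equation}
One expects \eqref{eqn:conj} for every $f$, and we call this the \emph{non-vanishing conjecture}.

For newforms attached to elliptic curves over $\QQ$, the conjecture follows from the transcendence of the Tate period \cite{bdgp}. No such argument is available in higher weight. Many $\LL$-invariants have been computed numerically (see \cite{abgt,bp}), and Bergdall and Pollack \cite{bp} conjecture a limiting distribution for their valuations as $k\to\infty$. This would imply \eqref{eqn:conj} for almost all forms of a given level. The strongest result that we know in this direction is due to An \cite{an}. He fixes an irreducible residual representation whose restriction to a decomposition group at $p$ is reducible and strongly generic. Using the ghost series, he determines the valuation of $\LL_f$ for all but $O(\log k)$ of the newforms of weight $k$ that lift it. His hypotheses exclude the smallest primes, the forms which are Eisenstein modulo $p$, and those whose residual representation is irreducible at $p$.

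The purpose of this article is to prove the non-vanishing conjecture for almost all newforms with none of these restrictions, and with a number of possible exceptions that is bounded independently of the weight. We do not prove the conjecture for every newform; see Remark~\ref{rem:limits}.

\subsection{Notation and conventions}
\label{subsec:notation}
The prime $p$ is arbitrary. We fix an embedding $\overline{\QQ}\hookrightarrow\overline{\QQ}_p$. Newforms are normalized and are counted individually, rather than by Galois orbits. We write $\QQ_p(f)$ for the field generated over $\QQ_p$ by the coefficients of $f$. Set
$$\psi(M)=[\SL_2(\ZZ):\Gamma_0(M)]=M\prod_{\ell\mid M}(1+\ell^{-1}),$$
and let $\tau(M)$ be the number of positive divisors of $M$.

Let $\mathcal S_k(N)$ be the $p$-new subspace of $S_k(\Gamma_0(Np),\overline{\QQ}_p)$. It has a basis consisting of the forms $f(dz)$, where $f$ is a newform of level $Mp$ with $M\mid N$, and $d\mid N/M$. We define two commuting semisimple operators $\LL$ and $\varepsilon$ on $\mathcal S_k(N)$ by letting them act on $f(dz)$ by $\LL_f$ and $\varepsilon_f$ respectively.

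Put $G=\GL_2(\QQ_p)$ and $K=\GL_2(\ZZ_p)$. The letter $E$ denotes a finite extension of $\QQ_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. Spaces of continuous functions are denoted by $C(-,-)$, and homomorphisms between topological representations are always continuous.

\subsection{The main results}
\label{subsec:results}
The dimension of $\mathcal S_k(N)$ grows linearly with $k$. Our first theorem says that the eigenspaces of $\LL$ do not grow.

\begin{thma}[Theorem~\ref{thm:modular} below]
Let $k\geq4$ be even and let $\lambda\in\overline{\QQ}_p$. Then
$$\dim\ker\big(\LL-\lambda\mid\mathcal S_k(N)\big)\leq 2\,\psi(Np).$$
In particular, at most $2\,\psi(Np)$ newforms of weight $k$ on $\Gamma_0(Np)$ have vanishing $\LL$-invariant.
\end{thma}

The second theorem concerns Teitelbaum's construction \cite{teitelbaum}. Let $\Gamma\subset\PGL_2(\QQ_p)$ be a discrete, cocompact and torsion-free subgroup, and let $W$ be a finite-dimensional $E$-representation of $\Gamma$ which contains a $\Gamma$-stable lattice. Let $S_k(\Gamma,W)$ be the space of $W$-valued rigid analytic modular forms of weight $k$ for $\Gamma$. Coleman integration, for the branch of the logarithm which takes the value $\lambda$ at $p$, gives a period map
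$$\delta_\lambda:S_k(\Gamma,W)\longrightarrow H^1(\Gamma,V_k\otimes W),$$
where $V_k$ is the space of polynomials of degree at most $k-2$; see \S\ref{subsec:mumford}. For arithmetic groups, the kernels of the maps $\delta_\lambda$ are the eigenspaces of Teitelbaum's $\LL$-operator.

\begin{thmb}[Theorem~\ref{thm:mumford} below]
For every even $k\geq4$ and every $\lambda\in E$,
$$\dim\ker\delta_\lambda\leq\frac{12}{k-1}\,\dim S_k(\Gamma,W).$$
\end{thmb}

The group $\Gamma$ need not be arithmetic here. The application to Hilbert modular forms is explained in Remark~\ref{rem:hilbert}. Theorem~A has the following consequences for \eqref{eqn:mtt} and \eqref{eqn:conj}.

\begin{corc}[Corollary~\ref{cor:density} below]\leavevmode
\begin{itemize}
\item[(i)] For all $p$, all $N$ and all even $k\geq16$, the kernel of $\LL$ on $\mathcal S_k(N)$ has dimension at most $\frac{72}{k-15}\dim\mathcal S_k(N)$.
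\item[(ii)] Fix $p$. Among all newforms of even weight $k$ on $\Gamma_0(Np)$ with $p\nmid N$ and $kN\leq X$, the proportion with $\LL_f=0$ is $O_p(1/\log X)$.
\item[(iii)] Let $k\geq4$ be even. With at most $\psi(Np)$ exceptions, every newform $f$ of weight $k$ on $\Gamma_0(Np)$ with $\varepsilon_f=1$ and $L(f,k/2)\neq0$ satisfies \eqref{eqn:mtt}.
\item[(iv)] Every newform $f$ of even weight $k\geq4$ on $\Gamma_0(Np)$ satisfies
$$[\QQ_p(f):\QQ_p(\LL_f)]\leq\psi(Np).$$
In particular, $\LL_f\neq0$ whenever $[\QQ_p(f):\QQ_p]>\psi(Np)$.
\end{itemize}
\end{corc}

The proofs are short, but they rest on deep results in the $p$-adic Langlands correspondence for $G$. Breuil attaches a Banach representation $B(k,\lambda)$ of $G$ to each pair $(k,\lambda)$. He shows that the newforms with a prescribed $\LL$-invariant give independent maps from one such representation to the completed cohomology of modular curves. The target does not depend on $k$. The source does, but its reduction modulo $p$ has length at most four, whatever $k$ and $\lambda$ may be. We may therefore count the maps modulo $p$, where only the weights between $2$ and $p+1$ intervene. We never need to know \emph{which} representation the reduction is. This is why no hypothesis on residual representations appears.

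\begin{rem}\label{rem:credit}
Bounding multiplicities in characteristic zero by those of Serre weights is the principle behind the conjecture of Breuil and M\'ezard \cite{bm}, and behind Pa\v{s}k\=unas' approach to it through representations of $G$ \cite{paskunasbm}. It is also well known that an irreducible Banach representation has finite multiplicity in completed cohomology, and much finer finiteness properties of such multiplicity spaces come from the theory developed in \cite{paskunasmontreal}. What we add is an explicit bound that is uniform in the representation, together with its application to \eqref{eqn:conj}, which to our knowledge has not been made before.
\end{rem}

\begin{rem}\label{rem:limits}
The argument treats all values of $\lambda$ alike, so it cannot remove the last exceptions at $\lambda=0$. It says nothing in weight two, and it does not give density one when the weight is fixed and the level grows. Unlike the results of \cite{an}, it gives no information on the valuation of $\LL_f$.
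\end{rem}

The article is arranged as follows. In \S\ref{subsec:breuil} and \S\ref{subsec:modp} we state the local results that we use, and in \S\ref{subsec:localbound} we deduce a bound for multiplicities. In \S\ref{subsec:global} we construct the Banach spaces to which this bound is applied. Theorem~A and Corollary~C are proved in \S\ref{subsec:modular}, and Theorem~B in \S\ref{subsec:mumford}. The appendix contains two dimension counts.

\section{Generalities on Banach representations of $\GL_2(\QQ_p)$}
\label{sec:local}

A \emph{unitary Banach representation} of $G$ is an $E$-Banach space $\Pi$ with a continuous action of $G$ and an open, bounded, $G$-stable $\OO$-submodule $\Pi^0$. We regard $\Pi^0$ as part of the data and set $\overline{\Pi}=\Pi^0/\varpi\Pi^0$. This is a smooth $\FF$-representation of $G$. One calls $\Pi$ \emph{admissible} if the invariants of every open subgroup in $\overline{\Pi}$ are finite-dimensional. One calls it \emph{absolutely irreducible} if it is non-zero and remains topologically irreducible over every finite extension of $E$. Both properties are preserved when $\Pi$ is twisted by $\eta\circ\det$, for a continuous character $\eta:\QQ_p^\times\to\OO^\times$. We denote this twist by $\Pi\otimes\eta$.

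\subsection{Breuil's representations}
\label{subsec:breuil}
Let $k\geq4$ be even and let $\lambda\in E$. Let $\log_\lambda$ be the branch of the $p$-adic logarithm with $\log_\lambda(p)=\lambda$, and let $\Omega$ be the $p$-adic upper half plane over $\QQ_p$. For an even integer $w$, the \emph{weight $w$ action} of $G$ on functions on $\Omega$ is given by
$$(g^{-1}F)(z)=\det(g)^{w/2}(cz+d)^{-w}F\Big(\frac{az+b}{cz+d}\Big),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
The centre acts trivially.

Let $O(k)$ be the space of rigid analytic functions on $\Omega_{/E}$ with the weight $k$ action. Let $V_k$ be the space of polynomials over $E$ of degree at most $k-2$, with the weight $2-k$ action. Following \cite{breuil1}, let $O(k,\lambda)$ be the space of functions on $\Omega$ whose restriction to each affinoid of the standard exhaustion has the form
$$F_0(z)+\sum_{i=1}^rP_i(z)\log_\lambda(z-z_i),$$
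with $F_0$ rigid analytic over $E$, $P_i\in V_k$ and $z_i\in\QQ_p$. It carries the weight $2-k$ action. Differentiating $k-1$ times gives a $G$-equivariant exact sequence
\begin{equation}\label{eqn:breuilseq}
0\longrightarrow V_k\longrightarrow O(k,\lambda)\longrightarrow O(k)\longrightarrow0.
\end{equation}
The space $O(k,\lambda)$ is a reflexive Fr\'echet space. Its strong dual $\Sigma(k,\lambda)$ is a locally analytic representation of $G$ on a space of compact type. It contains the locally algebraic representation $A(k)=V_k\otimes\St$, where $\St$ is the smooth Steinberg representation. Our normalization differs from Breuil's by a twist by a unitary character.

\begin{thm}[Breuil, Colmez]\label{thm:breuilcolmez}
There is a unitary Banach representation $B(k,\lambda)$ of $G$ with a $G$-equivariant map $\Sigma(k,\lambda)\to B(k,\lambda)$ such that:
\begin{itemize}
\item[(i)] $\Hom_G(B(k,\lambda),\Pi)\stackrel{\sim}{\longrightarrow}\Hom_G(\Sigma(k,\lambda),\Pi)$ for every unitary Banach representation $\Pi$;
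\item[(ii)] $B(k,\lambda)$ is admissible and absolutely irreducible.
\end{itemize}
\end{thm}

The construction and (i) are in \cite{breuil1,breuil2}. Assertion (ii) was conjectured by Breuil and is proved in \cite{colmezserie}. See also \cite[\S5.1]{emertonlg}.

\subsection{Reduction modulo $p$}
\label{subsec:modp}
The kernel of $K\to\GL_2(\FF_p)$ is a pro-$p$ group, so it has non-zero invariants in every non-zero smooth $\FF$-representation of $K$. Every such representation therefore contains an irreducible representation of $\GL_2(\FF_p)$. The latter are the \emph{Serre weights} $\Sym^r\FF^2\otimes\det^a$ with $0\leq r\leq p-1$. They are defined over $\FF_p$ and have dimension at most $p$.

By a \emph{principal series} we mean the smooth induction to $G$ of a smooth $\FF^\times$-valued character of the upper triangular subgroup. Barthel and Livn\'e \cite{bl} show that a principal series is either irreducible, or has length two with a one-dimensional constituent.

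\begin{thm}[Colmez--Dospinescu--Pa\v{s}k\=unas {\cite[Theorem 1.4]{cdp}}]\label{thm:cdp}
Let $B$ be an admissible, absolutely irreducible, unitary Banach representation of $G$. Then $\overline{B}$ has finite length. After a finite extension of $E$, its semisimplification is either irreducible, or is contained in the semisimplification of a direct sum of two principal series.
\end{thm}

This holds for every $p$. For the representations $B(k,\lambda)$ it goes back to Berger \cite{berger}, and for general $B$ with $p\geq5$ to Pa\v{s}k\=unas \cite{paskunasmontreal}.

\subsection{A uniform bound for multiplicities}
\label{subsec:localbound}

\begin{define}
For a unitary Banach representation $\Pi$ of $G$, set
$$s(\Pi)=\max_\sigma\,\dim_\FF\Hom_K(\sigma,\overline{\Pi}),\qquad s_1(\Pi)=\max_{\dim\sigma=1}\dim_\FF\Hom_K(\sigma,\overline{\Pi}),$$
where $\sigma$ runs over the Serre weights.
\end{define}

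\begin{prop}\label{prop:local}
Let $B$ and $\Pi$ be unitary Banach representations of $G$, with $B$ admissible and absolutely irreducible. Then
$$\dim_E\Hom_G(B,\Pi)\leq2\big(s(\Pi)+s_1(\Pi)\big).$$
\end{prop}

\begin{proof}
A finite extension of scalars does not decrease the left side. It does not change the right side, because the Serre weights are defined over $\FF_p$. We may therefore assume that $\overline{B}$ has the form described in Theorem~\ref{thm:cdp}.

Let $U\subset\Hom_G(B,\Pi)$ be a subspace of finite dimension $m$, and put
$$U^0=\{\varphi\in U:\varphi(B^0)\subset\Pi^0\}.$$
This is the unit ball for a norm on $U$, hence a free $\OO$-module of rank $m$. If $\varphi\in U^0$ induces the zero map $\overline{B}\to\overline{\Pi}$, then $\varpi^{-1}\varphi\in U^0$. Thus $U^0/\varpi U^0$ injects into $\Hom_G(\overline{B},\overline{\Pi})$. Let $\pi_1,\dots,\pi_t$ be the Jordan--H\"older factors of $\overline{B}$, with multiplicities. By the left exactness of $\Hom_G(-,\overline{\Pi})$,
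\begin{equation}\label{eqn:devissage}
m\leq\dim_\FF\Hom_G(\overline{B},\overline{\Pi})\leq\sum_{i=1}^t\dim_\FF\Hom_G(\pi_i,\overline{\Pi}).
\end{equation}

Choose a Serre weight $\sigma_i\subset\pi_i|_K$. Since $\pi_i$ is irreducible, $\sigma_i$ generates it under $G$. Restriction is therefore an injection
$$\Hom_G(\pi_i,\overline{\Pi})\hookrightarrow\Hom_K(\sigma_i,\overline{\Pi}).$$
It follows that each term of the sum in \eqref{eqn:devissage} is at most $s(\Pi)$, and that it is at most $s_1(\Pi)$ when $\pi_i$ is one-dimensional. If $t=1$ we are done. Otherwise, the $\pi_i$ are among the constituents of two principal series. By the result of Barthel and Livn\'e, the constituents of each principal series contribute at most $s(\Pi)+s_1(\Pi)$ in total. The proposition follows.
\end{proof}

\section{Multiplicities of $\LL$-invariants}
\label{sec:global}

\subsection{The global Banach spaces}
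\label{subsec:global}
One construction will serve for both theorems. Suppose that we are given:
\begin{itemize}
\item a subgroup $\Gamma\subset G$ such that $G=\bigsqcup_{i=1}^h\Gamma g_iK$ for finitely many $g_i\in G$;
\item a $\ZZ[\Gamma]$-module $\Delta$ which, for each $i$, is generated by finitely many elements $D_{i1},\dots,D_{in_i}$ over the group ring of $\Gamma_i=\Gamma\cap g_iKg_i^{-1}$;
\item a finite-dimensional $E$-representation $W$ of $\Gamma$ with a $\Gamma$-stable lattice $W^0$.
\end{itemize}
We give $W$ the norm defined by $W^0$, and set $n=n_1+\dots+n_h$.

\begin{define}
Let $\Pi(\Gamma,\Delta,W)$ be the space of maps $\Phi:\Delta\times G\to W$ which are additive in the first variable, continuous in the second, and satisfy
$$\Phi(\gamma D,\gamma g)=\gamma\,\Phi(D,g)\qquad(\gamma\in\Gamma).$$
The group $G$ acts on it by right translation in the second variable.
\end{define}

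\begin{lemma}\label{lem:global}
Every element of $\Pi=\Pi(\Gamma,\Delta,W)$ is bounded, and
\begin{equation}\label{eqn:supnorm}
\sup_{D,\,g}|\Phi(D,g)|=\max_{i,j}\,\max_{x\in K}|\Phi(D_{ij},g_ix)|.
\end{equation}
With this norm, $\Pi$ is a unitary Banach representation of $G$ satisfying
$$s(\Pi)+s_1(\Pi)\leq(p+1)\,n\dim W.$$
\end{lemma}

\begin{proof}
Write $g=\gamma g_ix$ with $\gamma\in\Gamma$ and $x\in K$. Then $\Phi(D,g)=\gamma\,\Phi(\gamma^{-1}D,g_ix)$, and $\gamma^{-1}D$ is a $\ZZ$-linear combination of elements $\beta D_{ij}$ with $\beta\in\Gamma_i$. For such $\beta$ we have
$$\Phi(\beta D_{ij},g_ix)=\beta\,\Phi(D_{ij},\beta^{-1}g_ix)\qquad\text{and}\qquad\beta^{-1}g_ix\in g_iK.$$
As $\Gamma$ acts on $W$ by isometries, this proves \eqref{eqn:supnorm}.

The defining conditions of $\Pi$ are preserved under uniform limits, so $\Pi$ is a Banach space, on which $G$ acts by isometries. By \eqref{eqn:supnorm}, the map $\Phi\mapsto\big(x\mapsto\Phi(D_{ij},g_ix)\big)_{i,j}$ is a $K$-equivariant isometric embedding of $\Pi$ into $C(K,W)^n$. Hence the open subgroup $K$ acts continuously, and so does $G$. Taking for $\Pi^0$ the unit ball, we also obtain a $K$-equivariant injection
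$$\overline{\Pi}\hookrightarrow C(K,\FF)^{\,n\dim W}.$$
Evaluation at the identity identifies $\Hom_K(\sigma,C(K,\FF))$ with the dual $\sigma^\vee$ of $\sigma$. Therefore $\dim\Hom_K(\sigma,\overline{\Pi})\leq n\dim W\cdot\dim\sigma$. This gives $s(\Pi)\leq p\,n\dim W$ and $s_1(\Pi)\leq n\dim W$.
\end{proof}

\subsection{Multiplicities in the case of modular curves}
\label{subsec:modular}
Let $\widetilde{\Gamma}_0(N)$ be the group of matrices in $\GL_2(\ZZ[1/p])$ which have positive determinant and are upper triangular modulo $N$. Strong approximation gives
$$G=\widetilde{\Gamma}_0(N)\,K,\qquad\widetilde{\Gamma}_0(N)\cap K=\Gamma_0(N).$$
Let $\Delta_0$ be the group of divisors of degree zero on $\PP^1(\QQ)$. By Manin's continued fraction argument \cite{manin}, it is generated over $\ZZ[\SL_2(\ZZ)]$ by the divisor $(\infty)-(0)$. It is therefore generated over $\ZZ[\Gamma_0(N)]$ by $\psi(N)$ elements. Set
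$$\HH(N)=\Pi\big(\widetilde{\Gamma}_0(N),\Delta_0,E\big).$$
Lemma~\ref{lem:global} shows that
\begin{equation}\label{eqn:sH}
s(\HH(N))+s_1(\HH(N))\leq(p+1)\,\psi(N)=\psi(Np).
\end{equation}

The space $\HH(N)$ is the completed compactly supported cohomology of the tower of modular curves of tame level $\Gamma_0(N)$. Indeed, let $K_r$ be the kernel of $K\to\GL_2(\ZZ/p^r\ZZ)$ and let $\mathfrak{H}$ be the complex upper half plane. The curve at level $r$ is $Y_r=\widetilde{\Gamma}_0(N)\backslash(\mathfrak{H}\times G/K_r)$. For $r\geq2$, the description of compactly supported cohomology by modular symbols \cite{as} reads
$$H^1_c(Y_r,\OO/\varpi^m)=\Hom_{\widetilde{\Gamma}_0(N)}\big(\Delta_0,C(G/K_r,\OO/\varpi^m)\big).$$
Since $\Delta_0$ is finitely generated over $\ZZ[\Gamma_0(N)]$, taking the direct limit over $r$ and then the inverse limit over $m$ yields the unit ball of $\HH(N)$. This is the description used in \cite{breuil2}. In particular, the Hecke operators $T_\ell$ with $\ell\nmid Np$ act on $\HH(N)$ and commute with $G$. For $M\mid N$ there are $\tau(N/M)$ degeneracy maps $\HH(M)\to\HH(N)$, which are continuous and $G$-equivariant.

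We recall how classical forms contribute to $\HH(N)$; see \cite{emertoninterp,breuil2}. Let $f$ be a newform of even weight $k\geq4$ on $\Gamma_0(Mp)$, where $M\mid N$, and suppose that $E$ contains $\QQ_p(f)$. The local component of $f$ at $p$ is an unramified twist of $\St$ determined by $k$ and $\varepsilon_f$. By the Eichler--Shimura isomorphism and Atkin--Lehner theory, the $f$-isotypic part of the classical cohomology of weight $k$ gives a subrepresentation
\begin{equation}\label{eqn:classical}
\HH(N)_f\cong\big(A(k)\otimes\eta_{k,\varepsilon_f}\big)^{\oplus\,2\tau(N/M)}
\end{equation}
of $\HH(N)$. Here $\eta_{k,\varepsilon_f}$ is a unitary character that depends only on $k$ and $\varepsilon_f$. The space $\HH(N)_f$ is the direct sum of the images of $\HH(M)_f$ under the degeneracy maps. For distinct newforms of weight $k$, the operators $T_\ell$ act on the spaces $\HH(N)_f$ through distinct systems of eigenvalues, so the sum of these spaces is direct.

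The $\LL$-invariant enters through the main theorem of \cite{breuil2}.

\begin{thm}[Breuil]\label{thm:breuilglobal}
Every $G$-equivariant map $A(k)\otimes\eta_{k,\varepsilon_f}\to\HH(M)_f$ extends to a continuous $G$-equivariant map
$$B(k,-\LL_f)\otimes\eta_{k,\varepsilon_f}\longrightarrow\HH(M).$$
\end{thm}

Breuil works with tame level $\Gamma_1(M)$. As $f$ has trivial character, his maps take values in the invariants of the diamond operators, which form $\HH(M)$. The sign in front of $\LL_f$ is a matter of convention and plays no role below.

\begin{thm}\label{thm:modular}
Let $k\geq4$ be even, let $\lambda\in\overline{\QQ}_p$ and let $e\in\{\pm1\}$. The subspace of $\mathcal S_k(N)$ on which $\LL=\lambda$ and $\varepsilon=e$ has dimension at most
$$s(\HH(N))+s_1(\HH(N))\leq\psi(Np).$$
Consequently, $\dim\ker(\LL-\lambda\mid\mathcal S_k(N))\leq2\,\psi(Np)$.
\end{thm}

\begin{proof}
Let $\mathcal{F}$ be the set of newforms $f$ of weight $k$ and level $M_fp$, with $M_f\mid N$, such that $\LL_f=\lambda$ and $\varepsilon_f=e$. The dimension in question is
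$$m=\sum_{f\in\mathcal F}\tau(N/M_f).$$
Choose $E$ to contain $\lambda$ and the coefficients of all $f\in\mathcal F$. Put
$$A=A(k)\otimes\eta_{k,e},\qquad B=B(k,-\lambda)\otimes\eta_{k,e}.$$
These representations are the same for all $f\in\mathcal F$.

By \eqref{eqn:classical}, the subspace $\bigoplus_{f\in\mathcal F}\Hom_G(A,\HH(N)_f)$ of $\Hom_G(A,\HH(N))$ has dimension at least $2m$. It is spanned by composites of maps $A\to\HH(M_f)_f$ with degeneracy maps. Each composite extends to $B$, by Theorem~\ref{thm:breuilglobal} and the continuity of the degeneracy maps. The subspace therefore lies in the image of the restriction map $\Hom_G(B,\HH(N))\to\Hom_G(A,\HH(N))$. By Theorem~\ref{thm:breuilcolmez}(ii) we may apply Proposition~\ref{prop:local} to $B$, and we find that
$$2m\leq\dim_E\Hom_G(B,\HH(N))\leq2\big(s(\HH(N))+s_1(\HH(N))\big).$$
Together with \eqref{eqn:sH}, this proves the first assertion. The second follows on summing over the two signs.
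\end{proof}

\begin{rem}\label{rem:sharp}
The bound $s+s_1$ can be attained. Take $N=1$ and $p\in\{5,7\}$. The space $\Hom_K(\sigma,\overline{\HH(1)})$ injects into $\Hom_{\SL_2(\ZZ)}(\Delta_0,\sigma^\vee)$. Suppose that $\sigma$ is a twist of $\Sym^r\FF^2$. Manin's relations show that the latter space is zero if $r$ is odd or $r=0$. Otherwise its dimension is $r+1-d_2-d_3$, where $d_j$ is the dimension of the invariants in $\sigma$ of an element of order $j$ in $\mathrm{PSL}_2(\ZZ)$. For $r=2,4,6$ the pair $(d_2,d_3)$ is $(1,1)$, $(3,1)$, $(3,3)$, and so this dimension is one. Thus $s+s_1\leq1$, and a newform of weight $k\geq4$ on $\Gamma_0(p)$ is determined by $(k,\varepsilon_f,\LL_f)$.
\end{rem}

\begin{cor}\label{cor:density}
Assertions \textup{(i)--(iv)} of Corollary~\textup{C} hold.
\end{cor}

\begin{proof}
(i) By Theorem~\ref{thm:modular} and Lemma~\ref{lem:pnew}, the ratio of the two dimensions is at most
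$$\frac{24(p+1)}{(k-1)(p-1)-14}=24\cdot\frac{p+1}{p-1}\cdot\frac{1}{k-1-\frac{14}{p-1}}\leq\frac{72}{k-15}.$$

(ii) For each pair $(k,N)$, at most $2\,\psi(Np)$ newforms have $\LL_f=0$. For $k\geq4$ this is Theorem~\ref{thm:modular}. For $k=2$ it holds because $\dim S_2(\Gamma_0(Np))\leq\psi(Np)$. Since $\psi(N)/N\leq\sum_{d\mid N}d^{-1}$, the total number of these newforms with $kN\leq X$ is at most
$$2(p+1)\,X\sum_{N\leq X}\frac{\psi(N)}{N}\leq2(p+1)\,\zeta(2)\,X^2.$$
It remains to compare this with Lemma~\ref{lem:total}.

(iii) By Theorem~\ref{thm:modular} with $\lambda=0$ and $e=1$, all but at most $\psi(Np)$ of these newforms have $\LL_f\neq0$. For them, \eqref{eqn:ezf} shows that the zero of $L_p(f,s)$ at $s=k/2$ is simple.

(iv) The Fontaine--Mazur invariant lies in $\QQ_p(f)$, and $\LL_{f^\rho}=\rho(\LL_f)$ for every $\rho\in\Gal(\overline{\QQ}_p/\QQ_p)$. The conjugates of $f$ over $\QQ_p(\LL_f)$ are thus $[\QQ_p(f):\QQ_p(\LL_f)]$ distinct newforms with the same weight, level, sign and $\LL$-invariant. Theorem~\ref{thm:modular} bounds their number by $\psi(Np)$.
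\end{proof}

\subsection{Multiplicities in the case of Mumford curves}
\label{subsec:mumford}
Let $\Gamma\subset\PGL_2(\QQ_p)$ and $W$ be as in \S\ref{subsec:results}, and set
$$S_k(\Gamma,W)=(O(k)\otimes W)^\Gamma.$$
We define $\delta_\lambda$ to be the connecting homomorphism obtained from \eqref{eqn:breuilseq}, so that there is an exact sequence
\begin{equation}\label{eqn:connecting}
(O(k,\lambda)\otimes W)^\Gamma\longrightarrow S_k(\Gamma,W)\stackrel{\delta_\lambda}{\longrightarrow}H^1(\Gamma,V_k\otimes W).
\end{equation}
Concretely, $\delta_\lambda$ sends a modular form to the class of the cocycle $\gamma\mapsto\gamma F-F$, where $F$ is a $(k-1)$-fold Coleman primitive of the form. Let $h$ be the number of orbits of $\Gamma$ on the vertices of the Bruhat--Tits tree.

\begin{thm}\label{thm:mumford}
For every even $k\geq4$ and every $\lambda\in E$,
$$\dim\ker\delta_\lambda\leq2(p+1)\,h\dim W\leq\frac{12}{k-1}\,\dim S_k(\Gamma,W).$$
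\end{thm}

\begin{proof}
Let $\widetilde{\Gamma}$ be the inverse image of $\Gamma$ in $G$. The set $\widetilde{\Gamma}\backslash G/K$ has $h$ elements. We apply \S\ref{subsec:global} to $\widetilde{\Gamma}$ and the trivial module $\Delta=\ZZ$, for which $n=h$. The resulting representation $\Pi$ is the space of continuous functions $\Phi:G\to W$ with $\Phi(\gamma g)=\gamma\,\Phi(g)$ for all $\gamma\in\widetilde{\Gamma}$.

An element $F\in(O(k,\lambda)\otimes W)^\Gamma$ is the same as a continuous $\widetilde{\Gamma}$-equivariant map $F:\Sigma(k,\lambda)\to W$. Define
$$\varphi_F:\Sigma(k,\lambda)\longrightarrow\Pi,\qquad\varphi_F(v)(g)=F(gv).$$
This map is $G$-equivariant. The space $\Sigma(k,\lambda)$ is barrelled, so the compact set $\bigcup_ig_iK$ acts on it equicontinuously. In view of \eqref{eqn:supnorm}, this shows that $\varphi_F$ is continuous. Since $F(v)=\varphi_F(v)(1)$, the assignment $F\mapsto\varphi_F$ is injective. By Theorem~\ref{thm:breuilcolmez}(i) we obtain an injection
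$$(O(k,\lambda)\otimes W)^\Gamma\hookrightarrow\Hom_G(B(k,\lambda),\Pi).$$
By Theorem~\ref{thm:breuilcolmez}(ii), Proposition~\ref{prop:local} and Lemma~\ref{lem:global}, the target has dimension at most $2(p+1)\,h\dim W$. The first inequality now follows from \eqref{eqn:connecting}.

The group $\Gamma$ acts freely on the tree, and the quotient graph has $h$ vertices and $(p+1)h/2$ edges. The genus $g$ of the Mumford curve $\Gamma\backslash\Omega$ therefore satisfies $g-1=(p-1)h/2$. The space $S_k(\Gamma,W)$ consists of the global sections of $\omega^{\otimes k/2}\otimes\mathcal W$, where $\omega$ is the canonical bundle and $\mathcal W$ is the flat bundle attached to $W$. As $\mathcal W$ has degree zero, the Riemann--Roch theorem gives
$$\dim S_k(\Gamma,W)\geq(k-1)(g-1)\dim W=\tfrac12(k-1)(p-1)\,h\dim W.$$
The second inequality follows, because $p+1\leq3(p-1)$.
\end{proof}

\begin{rem}\label{rem:hilbert}
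Let $F$ be a totally real field with a prime $\mathfrak p$ such that $F_{\mathfrak p}=\QQ_p$, and let $D$ be a totally definite quaternion algebra over $F$ which is split at $\mathfrak p$. Consider the automorphic forms on $D^\times$ with trivial central character, even weights $(k_\iota)_\iota$ and a sufficiently small level away from $\mathfrak p$, whose component at $\mathfrak p$ is a given unramified twist of $\St$. Let $\iota_0:F\to\overline{\QQ}_p$ be the embedding that induces $\mathfrak p$, and suppose that $k=k_{\iota_0}\geq4$.

The Teitelbaum $\LL$-invariants of these forms at $\mathfrak p$ are defined by realizing the forms in a finite sum of spaces $S_k(\Gamma,W)$, where $W$ is the algebraic representation attached to the remaining weights, twisted if necessary by a quadratic character; see \cite{teitelbaum,cmp}. Every embedding $\iota\neq\iota_0$ induces a prime other than $\mathfrak p$, at which $\Gamma$ is bounded. Hence $W$ contains a $\Gamma$-stable lattice, and Theorem~\ref{thm:mumford} applies. The forms with any prescribed Teitelbaum $\LL$-invariant at $\mathfrak p$ thus make up a proportion of at most $12/(k-1)$, uniformly in $F$, $D$, the level and the other weights.
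\end{rem}

\appendix
\section{Two dimension counts}
\label{app:dim}

We use the standard formulas for the dimensions of spaces of cusp forms and of newforms, as recorded in \cite{martin}.

\begin{lemma}\label{lem:pnew}
For even $k\geq4$,
$$\dim\mathcal S_k(N)\geq\frac{(k-1)(p-1)-14}{12}\,\psi(N).$$
\end{lemma}

\begin{proof}
We have $\dim\mathcal S_k(N)=\dim S_k(\Gamma_0(Np))-2\dim S_k(\Gamma_0(N))$, and
$$\dim S_k(\Gamma_0(M))=\frac{k-1}{12}\,\psi(M)-\frac12\,\nu_\infty(M)+c_2(k)\,\nu_2(M)+c_3(k)\,\nu_3(M).$$
Here $\nu_\infty$ counts the cusps, $\nu_j$ counts the elliptic points of order $j$, and $|c_2(k)|\leq\frac14$, $|c_3(k)|\leq\frac13$. As $p\nmid N$, we have $\psi(Np)=(p+1)\psi(N)$ and $\nu_\infty(Np)=2\nu_\infty(N)$. Moreover $0\leq\nu_j(Np)\leq2\nu_j(N)\leq2\psi(N)$. So the main terms contribute $\frac{1}{12}(k-1)(p-1)\psi(N)$ and the cusp terms cancel. The elliptic terms contribute at most $(\frac12+\frac23)\psi(N)=\frac{14}{12}\psi(N)$ in absolute value.
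\end{proof}

\begin{lemma}\label{lem:total}
As $X\to\infty$, the number of newforms of even weight $k$ on $\Gamma_0(Np)$ with $p\nmid N$ and $kN\leq X$ is $\gg_pX^2\log X$.
\end{lemma}

\begin{proof}
We keep only the squarefree $N\leq X^{1/2}$ prime to $p$, and the even $k$ with $X/(2N)\leq k\leq X/N$. For squarefree $N$, the number of newforms of weight $k$ on $\Gamma_0(Np)$ is
$$\frac{k-1}{12}\,\phi(Np)+O(\tau(Np)),$$
where $\phi$ is Euler's function. Since $\tau(Np)\ll\phi(Np)$ and $k\geq X^{1/2}/2$, this is $\gg k\,\phi(N)$ for large $X$. Summing over $k$ and then over $N$ gives the lower bound
\[
X^2\sum_{\substack{N\leq X^{1/2},\ p\nmid N\\ N\ \mathrm{squarefree}}}\frac{\phi(N)}{N^2}\gg_pX^2\log X.\qedhere
\]
\end{proof}

\end{document}
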